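\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\tO}{\widetilde{\mathcal{O}}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\br}{\mathrm{br}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\err}{\mathrm{err}}

\title{Distance Approximating Minors of General Graphs --\\ Nearly Tight Lower and Upper Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
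\maketitle

\begin{abstract}
Given a weighted graph with $k$ terminals, we ask how many non-terminals a minor must keep in order to preserve all terminal distances up to a factor $\alpha$. For general graphs, the known upper bounds were super-quadratic for every constant $\alpha$, and were $\calO(k^4)$ for $\alpha<3$.

We show that for every integer $q\ge1$ and every fixed $\eps>0$, every graph has a minor with distortion $2q-1+\eps$ and $\tO(k^{1+1/q})$ vertices and edges. In particular, $\tO(k^2)$ non-terminals suffice for distortion $1+\eps$. This is optimal up to the poly-logarithmic factor, and answers a question of Cheung, Goranci and Henzinger for every fixed $\eps$.

We also show that distortion below $3$ requires $k^{2-o(1)}$ non-terminals, and that distortion below $4$ requires $k^{3/2-o(1)}$. The previous bounds were $\Omega(k^{6/5})$ and $\Omega(k^{12/11})$. Hence the optimal exponent is $2$ for $1<\alpha<3$ and $3/2$ for $3<\alpha<4$. For all constant $\alpha>1$ we show that it is $1+\Theta(1/\alpha)$. Along the way we construct hypergraphs of girth five with $k^{3/2-o(1)}$ edges in every uniformity.
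\end{abstract}

\section{Introduction}

\emph{Vertex sparsification} replaces a large graph $G$ with a set $T$ of $k$ terminals by a small graph that behaves like $G$ on $T$. When the small graph is a minor of $G$, it also inherits every minor-closed property of $G$. This paper concerns minors that preserve terminal distances up to a multiplicative \emph{distortion} $\alpha$. We write $f(k,\alpha)$ for the number of non-terminals that such a minor needs in the worst case, over all graphs with $k$ terminals.

The two extremes were studied first. Gupta~\cite{Gup01} considered the \emph{Steiner Point Removal (SPR)} problem, where no non-terminal may remain. Krauthgamer, Nguyen and Zondiner~\cite{KNZ14} allowed no distortion, and proved $\Omega(k^2)\le f(k,1)\le\calO(k^4)$. Cheung, Goranci and Henzinger~\cite{CGH16} began the study of the trade-off in between. They proved that distortions below $2$, $2.5$, $3$ and $4$ require $\Omega(k^2)$, $\Omega(k^{5/4})$, $\Omega(k^{6/5})$ and $\Omega(k^{12/11})$ non-terminals respectively, and that $f(k,2q-1)=\calO(k^{2+2/q})$. To our knowledge these bounds have not been improved for general graphs. They leave open even whether some constant distortion can be achieved with $o(k^2)$ non-terminals. The authors of~\cite{CGH16} asked to narrow the gap around distortion $3$. They also asked whether general graphs, like planar graphs, have minors of near-quadratic size with distortion $1+\eps$.

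\subsection*{Further Related Work}

For SPR on general graphs, Filtser~\cite{Fil18} achieved distortion $\calO(\log k)$. Chen and Tan~\cite{CT24} proved the first super-constant lower bound, which Chandrasekaran et al.~\cite{CCCZ26} recently raised to $\Omega(\sqrt{\log k})$. Together with a reduction in~\cite{CGH16}, these results imply that $f(k,\alpha)$ is super-linear for every constant $\alpha$. For graphs excluding a fixed minor, SPR has constant distortion~\cite{CCL24}, and distortion $1+\eps$ is possible with near-linear size~\cite{CC25}.

A related line of work preserves the distances of given pairs in a subgraph with few \emph{edges}, either exactly~\cite{CE06} or up to $1+\eps$~\cite{KP22,NS24}. The approximate constructions rest on hopsets, in particular on the hierarchy of Thorup and Zwick~\cite{TZ06} as analysed in~\cite{HP19,EN19}. Their size bounds contain the number of vertices of $G$, so they do not give small minors. Pettie~\cite{Pet09} bounded the branching among the paths inside one level of this hierarchy, and Ashvinkumar et al.~\cite{ABD24} built hopsets whose paths have sub-polynomial congestion.

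\subsection*{Our Contributions}

Our main result is the following; Table~\ref{tab} compares it with the earlier bounds.

\begin{theorem}\label{thm:main}
Let $\alpha>1$ be fixed, and let $\tO$ hide a factor $(\log k)^{c}$ with $c=c(\alpha)$. Then
\[
\Omega\big(k^{1+1/\lfloor\alpha\rfloor}\big)\ \le\ f(k,\alpha)\ \le\ \tO\big(k^{1+1/\lceil(\alpha-1)/2\rceil}\big).
\]
Moreover, $f(k,\alpha)=k^{2\pm o(1)}$ for $1<\alpha<3$, and $f(k,\alpha)=k^{3/2\pm o(1)}$ for $3<\alpha<4$.
\end{theorem}

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l||c|c||c|c|}
\hline
Distortion & \multicolumn{2}{c||}{Upper Bound} & \multicolumn{2}{c|}{Lower Bound}\\ \hline
 & \cite{KNZ14,CGH16} & this paper & \cite{CGH16} & this paper\\ \hline\hline
$1<\alpha<2$ & $\calO(k^4)$ & $\tO(k^2)$ & $\Omega(k^2)$ & $-$\\
$2\le\alpha<3$ & $\calO(k^4)$ & $\tO(k^2)$ & $\Omega(k^{5/4})$ & $k^{2-o(1)}$\\
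$\alpha=3$ & $\calO(k^3)$ & $\tO(k^2)$ & $\Omega(k^{10/9})$ & $k^{3/2-o(1)}$\\
$3<\alpha<4$ & $\calO(k^3)$ & $\tO(k^{3/2})$ & $\Omega(k^{10/9})$ & $k^{3/2-o(1)}$\\
$4\le\alpha<5$ & $\calO(k^3)$ & $\tO(k^{3/2})$ & $\Omega(k^{21/20})$ & $\Omega(k^{4/3})$\\
$2q-1<\alpha<2q+1$ & $\calO(k^{2+2/q})$ & $\tO(k^{1+1/q})$ & $-$ & $\Omega(k^{1+1/\lfloor\alpha\rfloor})$\\ \hline
\end{tabular}
\caption{Bounds on the number of non-terminals for general graphs. In the first five rows, the earlier lower bound shown is the best one available anywhere in the range of that row.}
\label{tab}
\end{table}

For the lower bounds, we use the framework of~\cite{CGH16}, which places a copy of a small hard instance on every edge of a hypergraph on the terminals. We take the instance of Chen and Tan~\cite{CT24}, tuned so that the pairs it distorts are almost the closest pairs. Then no distortion is lost in the reduction, and what remains is a question on hypergraphs of high girth. To settle distortion below $4$ we need $s$-uniform hypergraphs of girth five with $k^{3/2-o(1)}$ edges for large $s$. Haymaker, Tait and Timmons~\cite{HTT24} obtained these for $s\le 6$ and left the general case open. We construct them for every $s$.

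The upper bounds follow from a statement about pairs (Theorem~\ref{thm:pairs}). Any $n$ pairs in any weighted graph can be preserved up to $1+\eps$ by a subgraph with only $n(\log n)^{\calO(\log(1/\eps))}$ vertices of degree at least three. Taking the union of shortest paths, as in~\cite{KNZ14,CGH16}, gives $\calO(n^2)$ instead. Theorem~\ref{thm:main} is the combination of Theorems~\ref{thm:lower} and~\ref{thm:upper} below.

\section{Preliminaries}

Let $G=(V,E,\ell)$ be a finite undirected graph with positive edge lengths and a set $T\subseteq V$ of $k$ terminals. It need not be connected. A \emph{minor} $H$ of $G$ is given by disjoint connected \emph{branch sets} in $G$, one for each vertex of $H$. Every edge of $H$ must correspond to an edge of $G$ between the two branch sets. Each terminal lies in a branch set of its own, and the corresponding vertex of $H$ is identified with that terminal. The edges of $H$ may receive arbitrary non-negative lengths.

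\begin{definition}[\cite{CGH16}]
A minor $H$ is an \emph{$\alpha$-distance approximating minor} ($\alpha$\emph{-DAM}) of $G$ if $d_G(t,t')\le d_H(t,t')\le\alpha\, d_G(t,t')$ for all $t,t'\in T$. It is an $(\alpha,y)$\emph{-DAM} if it also has at most $y$ non-terminals.
\end{definition}

Thus $f(k,\alpha)$ is the least $y$ such that every graph with $k$ terminals has an $(\alpha,y)$-DAM. We write $[s]=\{1,\dots,s\}$, and logarithms are to base $2$.

\section{Lower Bounds}\label{sec:lower}

All our lower bounds come from hypergraphs without short cycles.

\begin{definition}
A \emph{Berge cycle} of length $j\ge2$ in a hypergraph consists of distinct vertices $v_1,\dots,v_j$ and distinct edges $e_1,\dots,e_j$ with $v_t,v_{t+1}\in e_t$, where indices are taken modulo $j$. We let $\ex_s(k,L)$ be the maximum number of edges in an $s$-uniform hypergraph on $k$ vertices with no Berge cycle of length at most $L$.
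\end{definition}

Equivalently, the bipartite vertex--edge incidence graph has no cycle of length at most $2L$. We state the three theorems of this section, and then prove them in turn.

\begin{theorem}\label{thm:reduction}
For every integer $L\ge2$ and every $1\le\alpha<L$, there is an $s$ such that $f(k,\alpha)\ge\ex_s(k,L)$ for all $k$.
\end{theorem}

\begin{theorem}\label{thm:girth}
For every fixed $s\ge3$,
\[
\ex_s(k,3)\ge k^{2}\,2^{-\calO(\sqrt{\log k})}\qquad\text{and}\qquad \ex_s(k,4)\ge k^{3/2}\,2^{-\calO(\sqrt{\log k})}.
\]
\end{theorem}

The first of these two bounds is classical~\cite{RS78,EFR86}; we include it because the same proof gives both.

\begin{theorem}\label{thm:lower}
For every fixed $\alpha\ge1$, we have $f(k,\alpha)=\Omega(k^{1+1/\lfloor\alpha\rfloor})$. Moreover,
\[
f(k,\alpha)\ \ge\
\begin{cases}
k^{2}\,2^{-\calO(\sqrt{\log k})} & \text{if }\alpha<3,\\
k^{3/2}\,2^{-\calO(\sqrt{\log k})} & \text{if }\alpha<4,\\
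\Omega(k^{4/3}) & \text{if }\alpha<5.
\end{cases}
\]
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:reduction}}

\noindent\textbf{The Small Graph.} Fix an integer $c>\alpha/(L-\alpha)$. For an integer $h$, put $m=Lh$ and $M=cm$. We take $h$ so large that $2^h>4LMm$. The choice of $c$ gives
\begin{equation}\label{eq:gap}
\alpha(M+m)<LM .
\end{equation}
Let $\Gamma$ be a connected cubic graph of girth greater than $2LM$, which exists by~\cite{ES63}, and let $s$ be its number of vertices. The graph $G^*$ consists of $\Gamma$ with unit edge lengths, together with a terminal $t_v$ attached to each $v\in V(\Gamma)$ by an edge of length $M/2$. It has $5s/2$ edges. This is the instance of~\cite{CT24} with longer pendant edges, and the next lemma adapts their counting argument.

\begin{lemma}\label{lem:gadget}
Let $D$ be a graph on $V(\Gamma)$ with at most $5s/2$ edges, in which every edge $\{v,w\}$ has length at least $\min\{LM,\ M+d_\Gamma(v,w)\}$. Then there are $x,y$ with $d_\Gamma(x,y)=m$ and $d_D(x,y)\ge LM$.
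\end{lemma}

\begin{proof}
To each edge of $D$ of length less than $LM$, assign a shortest path in $\Gamma$ between its ends, called its \emph{route}. A route has fewer than $LM$ edges, so at most $5sLM$ directed $h$-edge paths of $\Gamma$ lie inside routes. Each of them is contained in at most $m2^{m-h}$ directed $m$-edge paths. There are $3s2^{m-1}$ directed $m$-edge paths in $\Gamma$, and $5sLMm2^{m-h}<3s2^{m-1}$. Hence some $m$-edge path $P$ has no $h$-edge subpath inside a route. Let $x,y$ be its ends. By the girth, $d_\Gamma(x,y)=m$.

Suppose that $D$ has an $x$--$y$ path of length less than $LM$. It has fewer than $L$ edges, and their routes form an $x$--$y$ walk in $\Gamma$ with fewer than $LM$ edges. By the girth, the union of this walk and $P$ is a tree. So the routes cover $P$, and each meets $P$ in a subpath. One of these subpaths has at least $m/L=h$ edges, a contradiction.
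\end{proof}

\noindent\textbf{Construction of $G$ and the Proof.} Let $\calT$ be an $s$-uniform hypergraph on $T=[k]$ with $\ex_s(k,L)$ edges and no Berge cycle of length at most $L$. As in~\cite{CGH16}, for each $R\in\calT$ we take a new copy of $G^*$ and identify its terminals with the elements of $R$. This copy is the \emph{group} $R$, and $G$ is the union of all groups. Distinct terminals are at distance at least $M$ in $G$.

Let $H$ be an $\alpha$-DAM of $G$. For each edge of $H$, fix an edge of $G$ to which it corresponds. If that edge lies in group $R$, we call the edge of $H$ an \emph{$R$-edge}. There are at most $5s/2$ $R$-edges for each $R$. The following facts are essentially from~\cite{CGH16}, and are proved in Appendix~\ref{app:lower}.

\begin{lemma}\label{lem:groups}
\emph{(a)} The branch set of a non-terminal of $H$ lies in a single group $R$, and all edges at this non-terminal are $R$-edges. \emph{(b)} If a terminal $t$ is incident to an $R$-edge, then $t\in R$.
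\end{lemma}

\begin{lemma}\label{lem:detour}
In any $\alpha$-DAM of $G$, a simple path of length less than $LM$ between two terminals of $R$ consists of $R$-edges.
\end{lemma}

\begin{proof}
Let $t_0,\dots,t_j$ be the terminals on the path, in order. The part between $t_{i-1}$ and $t_i$ has length at least $M$, so $j\le L-1$. By Lemma~\ref{lem:groups}, this part consists of $R_i$-edges for a single $R_i$, and $t_{i-1},t_i\in R_i$. Thus $t_0,R_1,t_1,\dots,R_j,t_j,R,t_0$ is a closed walk of length at most $2L$ in the incidence graph of $\calT$. Its edges therefore form a tree. The closed walk visits each $t_i$ only once, so it leaves $t_i$ along the edge by which it entered. Hence $R_1=\dots=R_j=R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Suppose that $H$ has fewer than $|\calT|$ non-terminals. Then some group $R$ contains none of their branch sets, so all $R$-edges join terminals of $R$. Lemma~\ref{lem:detour}, applied to $G$ itself, gives $d_G(t_v,t_w)\ge\min\{LM,M+d_\Gamma(v,w)\}$ for distinct $t_v,t_w\in R$. Since $H$ does not shorten terminal distances, the $R$-edges form a graph $D$ as in Lemma~\ref{lem:gadget}. For the pair $x,y$ given by that lemma, Lemma~\ref{lem:detour} yields $d_H(t_x,t_y)\ge LM$. But $d_G(t_x,t_y)\le M+m$, which contradicts~\eqref{eq:gap}.
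\end{proof}

\subsection{Proof of Theorem~\ref{thm:girth}}

We use the hypergraph built on a parabola that is studied in~\cite{HTT24}, following Ruzsa~\cite{Ruz93} and Lazebnik and Verstra\"ete~\cite{LV03}. Its $4$-cycles lead to quadratic equations. Those with a square discriminant can be excluded by Behrend's construction~\cite{Beh46}. The approach of~\cite{HTT24} is to make all other discriminants non-residues, which they achieve for $s\le6$. We instead make all \emph{positive} discriminants residues, and run Behrend's construction in a real quadratic ring. The resulting lemma is proved in Appendix~\ref{app:lower}.

\begin{lemma}\label{lem:behrend}
Fix a positive non-square integer $\Delta$, a non-zero integer $\gamma$, and $\gamma'\in\zz[\sqrt\Delta]$. Let $p$ be a large prime and let $\varphi:\zz[\sqrt\Delta]\to\ff_p$ be a ring homomorphism. Then there is a set $A\subseteq\ff_p$ of size at least $p\,2^{-\calO(\sqrt{\log p})}$ containing no three distinct elements $x,y,z$ with $\varphi(\gamma)(x-z)=\varphi(\gamma')(y-z)$.
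\end{lemma}

\noindent\textbf{The Prime and the Set.} Let $p$ be a large prime with $p\equiv-1\pmod{8\cdot(2^s)!}$. By quadratic reciprocity, $-1$ is a non-residue modulo $p$, and every prime up to $2^s$ is a residue. Hence a product of integers from $\{\pm1,\dots,\pm2^s\}$ is a residue if and only if it is positive.

For $j\in\{2,3,4\}$, a \emph{pattern} is a cyclic sequence $i_1,\dots,i_j\in[s]$ in which consecutive entries differ. Its coefficients are $c_t=2^{i_{t+1}}-2^{i_t}$. They are non-zero and sum to zero. For $j=4$ we also have $c_1+c_3\ne0$, since $2^{i_1}+2^{i_3}=2^{i_2}+2^{i_4}$ would force $i_1\in\{i_2,i_4\}$. Consider the following equations over $\ff_p$:
\begin{align}
c_1(x-z)&=-c_2(y-z) &&\text{for each pattern with } j=3,\label{eq:three}\\
c_1(c_1+c_3)(x-z)&=(-c_1c_2+w)(y-z) &&\text{for each pattern with } j=4,\ \Delta>0,\ w^2=\Delta,\label{eq:four}
\end{align}
where $\Delta=c_1c_2c_3c_4$, and $w$ ranges over both square roots of $\Delta$ in $\ff_p$.

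Lemma~\ref{lem:behrend} applies to each of these equations. For~\eqref{eq:four} with $\Delta$ not a perfect square, let $\varphi$ send $\sqrt\Delta$ to $w$. In all other cases the coefficients are fixed integers, and we use the ring $\zz[\sqrt2]$. There are $\calO_s(1)$ equations, and all are translation invariant. Intersecting independent random translates of the corresponding sets gives a set $A\subseteq\ff_p$ with $|A|\ge p\,2^{-\calO(\sqrt{\log p})}$ in which none of the equations has a solution with $x,y,z$ distinct.

\medskip
\noindent\textbf{The Hypergraph.} The vertex set is $[s]\times\ff_p^2$. For each $u\in\ff_p^2$ and $a\in A$ there is an edge
\[
e(u,a)=\big\{\big(i,\ u+2^i(a,a^2)\big): i\in[s]\big\}.
\]
These $p^2|A|$ edges are distinct, and two different edges with the same $a$ are disjoint. Consider a Berge cycle of length $j\le4$ with edges $e(u_t,a_t)$. Then $a_t\ne a_{t+1}$ for all $t$. The first coordinates of its vertices form a pattern, and summing the differences of consecutive vertices gives
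\begin{equation}\label{eq:cycle}
\sum_t c_ta_t=0,\qquad \sum_t c_ta_t^2=0 .
\end{equation}
If $j=2$, the first equation gives $a_1=a_2$. If $j=3$, it gives a solution $(a_1,a_2,a_3)$ of~\eqref{eq:three} in distinct elements. Both are impossible.

Let $j=4$, and put $b_t=a_t-a_4$ and $\gamma=c_1(c_1+c_3)$. As $\sum_tc_t=0$, the equations~\eqref{eq:cycle} also hold for the $b_t$. Eliminating $b_3$ gives $\gamma b_1^2+2c_1c_2b_1b_2+c_2(c_2+c_3)b_2^2=0$. We multiply by $\gamma$ and use $(c_1+c_3)(c_2+c_3)=c_1c_2-c_3c_4$ to obtain
\[
(\gamma b_1+c_1c_2b_2)^2=\Delta\, b_2^2 .
\]
Since $b_1\neq0$ and $\gamma\ne0$ in $\ff_p$, we have $b_2\ne0$. So $\Delta$ is a residue, and hence positive. Taking square roots shows that the distinct elements $a_1,a_2,a_4$ solve~\eqref{eq:four}, a contradiction.

By the prime number theorem for arithmetic progressions, for all large $k$ we can choose $p=\Theta(\sqrt k)$ with $sp^2\le k$. Adding isolated vertices gives the bound on $\ex_s(k,4)$. The cases $j=2,3$ used only the first equation in~\eqref{eq:cycle}. So the same construction on $[s]\times\ff_p$, with $a$ in place of $(a,a^2)$ and $p=\Theta(k)$, gives the bound on $\ex_s(k,3)$.\qed

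\subsection{Proof of Theorem~\ref{thm:lower}}

The cases $\alpha<3$ and $\alpha<4$ follow from Theorems~\ref{thm:reduction} and~\ref{thm:girth}. For $\alpha<5$ we use \cite[Theorem 1.2(b)]{HTT24}, which states that $\ex_s(k,5)=\Omega(k^{4/3})$ for every fixed $s$.

For general $\alpha$, take $L=\lfloor\alpha\rfloor+1$ and use the standard deletion argument, as in~\cite{CGH16}. Pick each $s$-set independently with probability $\theta k^{L/(L-1)-s}$, where $\theta<1$ is a small constant. The expected number of edges is $\Omega_s(\theta k^{L/(L-1)})$. The expected number of Berge cycles of length $j$, for $2\le j\le L$, is at most $\theta^jk^{j/(L-1)}\le\theta^2k^{L/(L-1)}$. Deleting an edge from each such cycle shows that $\ex_s(k,L)=\Omega(k^{L/(L-1)})$.\qed

\section{Minor Construction for General Graphs}\label{sec:upper}

In this section we construct subgraphs with little branching, and then turn them into minors. For a graph $H$, let $\br(H)=\sum_v\max\{\deg_H(v)-2,0\}$. The next lemma is the familiar last step of the constructions in~\cite{KNZ14,CGH16}; see Appendix~\ref{app:upper}.

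\begin{lemma}\label{lem:minor}
Let $H$ be a subgraph of $G$ with $d_H(t,t')\le\alpha\,d_G(t,t')$ for all $t,t'\in T$. Then $G$ has an $(\alpha,\br(H))$-DAM with $\calO(k+\br(H))$ edges.
\end{lemma}

We regard each edge of $G$ as a line segment of its length, and a \emph{point} may lie inside an edge. We write $d$ for the distance between points, and $B(z,r)$ for the closed ball. A \emph{pair} is an ordered pair of distinct points at finite distance, and this distance is its \emph{length}. Any finite set of points can be turned into vertices by subdividing edges, and this does no harm. Indeed, given a subgraph of the subdivision, keep the edges of $G$ that it contains entirely. This leaves its distances between original vertices unchanged, and does not increase $\br$.

The construction has three steps. Section~\ref{sec:plans} shows that little branching is needed for two kinds of connections: exact paths that are nowhere crowded, and approximate paths to a common target set. Sections~\ref{sec:reduce} and~\ref{sec:local} replace arbitrary pairs by such connections.

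\subsection{Plans and their Realization}\label{sec:plans}

\begin{definition}[Plan]
A \emph{plan} $\calS=(F,\calR)$ consists of a finite set $F$ of pairs, called \emph{links}, and a finite set $\calR$ of \emph{requests} $(x,A)$. Here $x$ is a point and $A$ is a finite \emph{target set} of points with $d(x,A)<\infty$. The \emph{size} of $\calS$ is $|F|+|\calR|$. Its \emph{load} is the number of distinct target sets plus
\[
\max_z\ \big|\{(u,v)\in F:\ d(z,u)\le2d(u,v)\}\big| .
\]
Let $H$ be a spanning subgraph of a subdivision of $G$ in which all points named in $\calS$ are vertices. Then $H$ \emph{realizes} $\calS$ if $d_H(u,v)=d(u,v)$ for every link and $d_H(x,A)\le5d(x,A)$ for every request. The plan \emph{serves} a set of pairs with \emph{stretch} $\sigma$ if it names their endpoints and every realization satisfies $d_H(u,v)\le\sigma d(u,v)$ on these pairs.
\end{definition}

Size and load are subadditive under unions of plans. The proof of the next lemma uses the path-buying idea of Baswana et al.~\cite{BKMP10}.

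\begin{lemma}\label{lem:realize}
A plan of size $N\ge2$ and load $\Lambda$ has a realization $H$ with $\br(H)=\calO(N\Lambda\log^2N)$.
\end{lemma}

\begin{proof}
Subdivide $G$ at the points of the plan and number the edges $e_1,e_2,\dots$. Among the shortest paths between two vertices, call \emph{canonical} the one that minimizes the sum of $2^i$ over its edges $e_i$. Subpaths of canonical paths are canonical, so two canonical paths that meet do so in a single subpath (cf.~\cite{CE06}).

We build $H$ by adding at most $N$ canonical paths. Suppose that we add $P$, and that $c$ earlier paths contain a vertex of $P$ other than its last. Then $\br(H)$ grows by $\calO(c+1)$. This is because a vertex whose contribution grows is either the last vertex of $P$, or an end of $P\cap Q$ for one of these $c$ paths $Q$.

\smallskip
\noindent\emph{Links.} If a path of length at most $d(u,v)$ starts at $z$ and meets the path of the link $(u,v)$, then $d(z,u)\le2d(u,v)$. Therefore
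\begin{equation}\label{eq:longer}
\text{a path $P$ meets at most $\Lambda$ link paths that are at least as long as $P$.}
\end{equation}
We first add the canonical paths of all links, longest first. By~\eqref{eq:longer}, this costs $\calO(N\Lambda)$.

\smallskip
\noindent\emph{Requests.} Choose an integer $L=\calO(\log N)$ with $1+NL\le2^L$. We partition the vertices of every added path into at most $L$ subpaths, called \emph{blocks}, each having at most a $1/L$ fraction of the length of the path. The \emph{excess} of a vertex $z$ for a target set $A$ is $\xi_A(z)=d_H(z,A)-d(z,A)$ in the current graph $H$. It is $\infty$ if $z$ is not connected to $A$ in $H$. Excesses never increase.

We process the requests $(x,A)$ in non-decreasing order of $h=d(x,A)$, skipping those with $h=0$. Put $\delta=2h/L$. Call an added path \emph{short} if its length is at most $h$. All paths added for earlier requests will be short. Within a block of a short path, excesses differ by at most $\delta$.

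Let $x=z_0,z_1,\dots,z_t$ be the canonical path from $x$ to a nearest point of $A$. For $0\le i\le L$, let $s_i$ be the first index with $\xi_A(z_{s_i})\le2i\delta$. It exists because $\xi_A(z_t)=0$. Let $m_i$ be one plus the number of blocks of short paths that meet $\{z_r:r<s_i\}$. Then $1\le m_L\le\dots\le m_0\le2^L$, so some $i<L$ has $m_i\le2m_{i+1}$. We add the prefix $z_0,\dots,z_{s_i}$ to $H$.

Afterwards every vertex of the prefix has excess at most $2i\delta\le4h$. In particular $d_H(x,A)\le5h$, as required. The prefix, without its last vertex, meets fewer than $m_i$ short paths, and at most $\Lambda$ other paths by~\eqref{eq:longer}. So the step costs $\calO(\Lambda+m_{i+1})$.

It remains to sum the values $m_{i+1}$. For a block $b$ of a short path and a target set $A$, define the \emph{rank} of $(b,A)$ as
\[
\min\Big\{2L,\ \big\lceil\min_{z\in b}\xi_A(z)/\delta\big\rceil\Big\},
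\]
using the current $\delta$. Since $\delta$ never decreases, ranks never increase. Consider a block counted in $m_{i+1}$. Before the step it has a vertex of excess greater than $(2i+2)\delta$. So all its vertices have excess greater than $(2i+1)\delta$, and its rank is at least $2i+2$. This block meets the prefix, so after the step its rank is at most $2i$. Thus at least $m_{i+1}-1$ ranks drop in the step. There are at most $NL$ blocks and $\Lambda$ target sets, and each rank drops at most $2L$ times. The total cost is therefore $\calO(N\Lambda L^2)$.
\end{proof}

\subsection{Reduction to Local Pairs}\label{sec:reduce}

The following notion plays the role of the truncated bunches of Pettie~\cite{Pet09}.

\begin{definition}
Let $Y$ be a finite set of points and let $K\ge1$ be real. A pair $(u,v)$ of points of $Y$ is \emph{$K$-local} in $Y$ if $|Y\cap B(u,5d(u,v))|\le K$. The set of these pairs is denoted by $\Loc(Y,K)$.
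\end{definition}

\begin{lemma}\label{lem:count}
We have $|\Loc(Y,K)|\le K|Y|$. Moreover, let $F\subseteq\Loc(Y,K)$, let $\lambda$ be the largest length of a pair in $F$, and suppose that some point $z$ has $d(z,u)\le2\lambda$ for all $(u,v)\in F$. Then $|F|\le K^2$.
\end{lemma}

\begin{proof}
For fixed $u$, the definition applied to the longest local pair $(u,v)$ shows that at most $K$ local pairs start at $u$. For the second statement, let $(u^*,v^*)\in F$ have length $\lambda$. All endpoints of pairs in $F$ lie in $B(u^*,5\lambda)$, which contains at most $K$ points of $Y$.
\end{proof}

The next lemma is our main tool. Its hierarchy is that of Thorup and Zwick~\cite{TZ06}, with the density nets of Chan, Dinitz and Gupta~\cite{CDG06} in place of random samples. The usual analysis~\cite{HP19,EN19} accumulates an error at each of the $\kappa$ levels, and would give $B=(\kappa/\eps)^{\calO(\kappa)}$ below. Claim~\ref{cl:interval} avoids this accumulation, which is what makes our final bound poly-logarithmic. Throughout, $C=10^{12}$.

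\begin{lemma}\label{lem:reduce}
Let $0<\eps\le1$, let $\kappa\ge1$ be an integer, and put $B=(C/\eps)^{\kappa+1}$. Let $F\subseteq\Loc(Y,K)$, and let $1=W_0<W_1<\dots<W_\kappa$ be reals with $W_\kappa>BK^2$. Then there are point sets $A_0,\dots,A_{\kappa-1}$ with $|A_j|\le B|F|/W_j$, and a set $\calR$ of at most $\kappa B|F|$ requests with targets among the $A_j$, such that the following holds. If for each $j<\kappa$ a plan $\calS_j$ serves $\Loc(A_j,W_{j+1}/W_j)$ with stretch $\sigma\ge1$, then the union of $\calR$ and all the $\calS_j$ serves $F$ with stretch $(1+\eps)\sigma$.
\end{lemma}

\noindent\textbf{Construction.} Let $\beta=20\lceil(10^{11}/\eps)^{\kappa+1}\rceil$, so that $\beta+1\le B$. For each $(u,v)\in F$, fix a shortest $u$--$v$ path and place $\beta+1$ equally spaced \emph{samples} on it, including $u$ and $v$. Let $X$ be the set of all samples, so $|X|\le B|F|$. For $0\le j\le\kappa$, define
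\[
\rho_j(z)=\min\{r\ge0:\ |X\cap B(z,r)|\ge W_j\},
\]
with $\rho_j(z)=\infty$ if there is no such $r$. Then $\rho_j(z')\le\rho_j(z)+d(z,z')$, and $\rho_0=0$ on $X$.

For $j<\kappa$, scan the samples $x$ with finite $\rho_j(x)$ in non-decreasing order of $\rho_j(x)$. Put $x$ into $A_j$ if $B(x,\rho_j(x))$ is disjoint from $B(a,\rho_j(a))$ for all $a$ already in $A_j$. The chosen balls are disjoint, so $|A_j|\le|X|/W_j$. Every scanned $x$ satisfies $d(x,A_j)\le2\rho_j(x)$, and we put the request $(x,A_j)$ into $\calR$.

Now let $H$ be any realization of the union of $\calR$ and the $\calS_j$.

\begin{claim}\label{cl:jump}
Let $x,y\in X$ and $j<\kappa$, and let $r<\infty$ satisfy $\rho_j(x),\rho_j(y)\le r$. If $\rho_{j+1}(x)>10d(x,y)+221r$, then $d_H(x,y)\le\sigma\,(d(x,y)+40r)$.
\end{claim}

\begin{proof}
Write $D=d(x,y)$. The requests give $a,b\in A_j$ with $d_H(x,a),d_H(y,b)\le10r$, so $d(a,b)\le D+20r$. Any $a'\in A_j\cap B(a,5d(a,b))$ has $d(x,a')\le5D+110r$, and hence $\rho_j(a')\le5D+111r$. So the ball $B(a',\rho_j(a'))$ lies in $B(x,10D+221r)$, which contains fewer than $W_{j+1}$ samples. These balls are disjoint and contain at least $W_j$ samples each. Thus either $a=b$, or $(a,b)$ is $(W_{j+1}/W_j)$-local in $A_j$. In both cases $d_H(x,y)\le20r+\sigma(D+20r)$.
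\end{proof}

Fix $(u,v)\in F$. Rescale all lengths so that $d(u,v)=\beta$, and identify the samples of this pair with the integers $0,\dots,\beta$. Each such sample $z$ satisfies
\begin{equation}\label{eq:top}
\rho_\kappa(z)>\beta .
\end{equation}
To see this, consider the pairs $(u',v')\in F$ that have a sample in $B(z,\beta)$. They include $(u,v)$, and they satisfy $d(z,u')\le\beta+d(u',v')$. By Lemma~\ref{lem:count} there are at most $K^2$ of them. So the ball contains at most $BK^2<W_\kappa$ samples.

An \emph{interval} $I=[x,y]$ consists of the integers from $x$ to $y$, where $0\le x\le y\le\beta$. Its length is $|I|=y-x$, and its \emph{error} is $\err(I)=d_H(x,y)/\sigma-|I|$. The error is subadditive when intervals are joined at a common end. Put $E=500^\kappa$.

\begin{claim}\label{cl:unit}
Every interval of length one has error at most $E$.
\end{claim}

\begin{proof}
Let the interval be $[x,x+1]$, and let $j<\kappa$ be largest with $\rho_j(x)\le500^j$. Then $\rho_{j+1}(x)>500^{j+1}$. This follows from maximality if $j<\kappa-1$, and from~\eqref{eq:top} and $\beta\ge500^\kappa$ otherwise. Claim~\ref{cl:jump} with $r=2\cdot500^j$ bounds the error by $80\cdot500^j\le E$.
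\end{proof}

For $j<\kappa$, call $I$ \emph{$j$-good} if $\rho_{j+1}(z)>20|I|$ for all $z\in I$. Put $\mu=2\sqrt{13000/\eps}$.

\begin{claim}\label{cl:interval}
Every $j$-good interval $I$ satisfies $\err(I)\le\frac\eps2|I|+E\mu^j\sqrt{|I|}$.
\end{claim}

\begin{proof}
We use induction on $j$, and for fixed $j$ induction on $|I|$. The case $|I|=0$ is trivial. For $j=0$, Claim~\ref{cl:jump} with $r=0$ gives $\err(I)\le0$.

Let $j\ge1$ and $|I|\ge1$, and put $r=\eps|I|/320$. Call $z\in I$ \emph{dense} if $\rho_j(z)\le r$. Let $I'$ be the interval from the first dense point to the last. If there is no dense point, omit $I'$ and read $|I'|$ as $0$. We first show that
\begin{equation}\label{eq:inside}
\err(I')\le\tfrac\eps2|I'|+\tfrac12E\mu^j\sqrt{|I|}.
\end{equation}
If $|I'|\ge|I|/4$, then Claim~\ref{cl:jump} applies to the ends of $I'$, because $10|I'|+221r\le20|I|$. It gives $\err(I')\le40r\le\frac\eps2|I'|$. If $|I'|<|I|/4$, then $I'$ is a shorter $j$-good interval, and~\eqref{eq:inside} follows by induction.

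The rest of $I$ consists of at most two unit intervals adjacent to $I'$, and at most two intervals with no dense point. Cut the latter into as few pieces as possible of length at most $\max\{1,\lfloor r/20\rfloor\}$, a quantity that is at least $r/40$. Altogether we obtain at most $40|I|/r+4\le13000/\eps$ pieces. Each piece $J$ has length one or is $(j-1)$-good. By Claim~\ref{cl:unit} or by induction, $\err(J)\le\frac\eps2|J|+E\mu^{j-1}\sqrt{|J|}$. By the Cauchy--Schwarz inequality, $\sum_J\sqrt{|J|}\le\frac\mu2\sqrt{|I|}$. So the pieces have total error at most $\frac\eps2(|I|-|I'|)+\frac12E\mu^j\sqrt{|I|}$. Adding~\eqref{eq:inside} proves the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:reduce}]
Cut $[0,\beta]$ into $20$ intervals of equal length. By~\eqref{eq:top}, they are $(\kappa-1)$-good. Hence
\[
\err([0,\beta])\le\tfrac\eps2\beta+E\mu^{\kappa-1}\sqrt{20\beta}\le\eps\beta,
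\]
where the last step uses $80E^2\mu^{2\kappa-2}/\eps^2\le(1.3\cdot10^{10})^\kappa/\eps^{\kappa+1}\le\beta$. This says that $d_H(u,v)\le(1+\eps)\sigma\,d(u,v)$.
\end{proof}

\subsection{Serving Local Pairs}\label{sec:local}

We could serve $K$-local pairs by making them links, but the resulting load $K^2$ is too large. Instead we apply Lemma~\ref{lem:reduce} recursively with six levels. Each round replaces $K$ by $\sqrt K$.

\begin{lemma}\label{lem:local}
Let $0<\delta\le1$ and $K_0=(C/\delta)^7$. Let $t\ge0$ be an integer and $1\le K\le K_0^{2^t}$. For every finite point set $Y$, some plan of size at most $K^7|Y|$ and load at most $7^tK_0^2$ serves $\Loc(Y,K)$ with stretch $(1+\delta)^t$.
\end{lemma}

\begin{proof}
We use induction on $t$. If $K\le K_0$, make all pairs of $\Loc(Y,K)$ links. By Lemma~\ref{lem:count}, the size is at most $K|Y|$ and the load is at most $K^2$.

Otherwise $t\ge1$. Apply Lemma~\ref{lem:reduce} to $F=\Loc(Y,K)$ with $\eps=\delta$, $\kappa=6$ and $W_j=K^{j/2}$. Here $B=K_0<K$, so $W_6=K^3>BK^2$ and $B|F|\le K^2|Y|$. By induction, each of the six sets $\Loc(A_j,\sqrt K)$ is served with stretch $(1+\delta)^{t-1}$ by a plan of size at most $K^{7/2}\cdot K^2|Y|$ and load at most $7^{t-1}K_0^2$. The union has size at most $6(K^2+K^{11/2})|Y|\le K^7|Y|$, and load at most $6+6\cdot7^{t-1}K_0^2\le7^tK_0^2$.
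\end{proof}

\subsection{Stretch-$(1+\eps)$ Guarantee}

We now apply Lemma~\ref{lem:reduce} once more, with doubly exponential thresholds. They are chosen so that the small size of $A_j$ cancels the factor $K^7$ in Lemma~\ref{lem:local}.

\begin{theorem}\label{thm:pairs}
Let $0<\eps\le1/2$ and $n\ge4$, and let $F$ be a set of at most $n$ pairs of vertices of a weighted graph $G$. Then $G$ has a subgraph $H$ with $d_H(u,v)\le(1+\eps)d_G(u,v)$ for all $(u,v)\in F$, and
\[
\br(H)\le n\,(1/\eps)^{\calO(\log\log n)}=n\,(\log n)^{\calO(\log(1/\eps))}.
\]
The implied constant is absolute.
\end{theorem}

\begin{proof}
If $\eps\le1/n$, take the union of the canonical shortest paths. It has $\br(H)=\calO(n^2)=\calO(n/\eps)$. So assume that $\eps>1/n$.

Put $W_0=1$ and $W_j=2^{(8/7)^{j-1}}$ for $j\ge1$. Then $(W_{j+1}/W_j)^7\le128\,W_j$ for all $j\ge0$. Let $\kappa\ge1$ be the least integer with $W_\kappa>(3C/\eps)^{\kappa+1}(2n)^2$. The logarithm of the right side is $\calO(\kappa\log n)$, so $\kappa=\calO(\log\log n)$.

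Every pair of $F$ is $2n$-local in the set of endpoints of $F$. We apply Lemma~\ref{lem:reduce} with $\eps/3$ in place of $\eps$, so that $B=(3C/\eps)^{\kappa+1}$. We serve each set $\Loc(A_j,W_{j+1}/W_j)$ by Lemma~\ref{lem:local} with $t=\kappa$ and $\delta=\eps/(3\kappa)$. This is allowed because $W_\kappa\le2^{2^\kappa}$. The resulting plan serves $F$ with stretch
\[
(1+\eps/3)\big(1+\eps/(3\kappa)\big)^\kappa\le e^{2\eps/3}\le1+\eps .
\]
Its size $N$ and load $\Lambda$ satisfy
\[
N\le\kappa Bn+\sum_{j<\kappa}128\,W_j\cdot\frac{Bn}{W_j}=129\,\kappa Bn,
\qquad
\Lambda\le\kappa+\kappa\,7^\kappa(3C\kappa/\eps)^{14}.
\]
Since $\eps\le1/2$, each of $N/n$, $\Lambda$ and $\log N$ is at most $(1/\eps)^{\calO(\log\log n)}$. Lemma~\ref{lem:realize} gives the required subgraph of a subdivision of $G$, and hence of $G$.
\end{proof}

To choose the pairs we use a spanner of the terminal metric, as in~\cite{CGH16}.

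\begin{lemma}[\cite{ADD93}]\label{lem:spanner}
For every integer $q\ge1$, every weighted graph on $k$ vertices has a subgraph with $\calO(k^{1+1/q})$ edges in which all distances grow by a factor of at most $2q-1$.
\end{lemma}

Apply this lemma to the graph on $T$ in which any two terminals at finite distance are joined by an edge of length $d_G(t,t')$. Let $F$ be the edge set of the spanner. The subgraph that Theorem~\ref{thm:pairs} gives for $F$ has stretch at most $(2q-1)(1+\eps)$ on all terminal pairs. Since $|F|\le k^2$, Lemma~\ref{lem:minor} now yields our upper bound.

\begin{theorem}\label{thm:upper}
Let $q\ge1$ be an integer and $0<\eps\le1/2$. Every graph with $k\ge4$ terminals has a $(2q-1)(1+\eps)$-DAM with at most $k^{1+1/q}(\log k)^{\calO(\log(1/\eps))}$ vertices and edges. The implied constant is absolute.
\end{theorem}

For fixed $\alpha>1$, the integer $q=\lceil(\alpha-1)/2\rceil$ satisfies $2q-1<\alpha$, so a small enough $\eps$ gives the upper bound of Theorem~\ref{thm:main}. Also, $q=\lceil\log k/\log\log k\rceil$ gives distortion $\calO(\log k/\log\log k)$ with $\tO(k)$ non-terminals.

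\section{Discussion and Open Problems}

We have determined the exponent of $f(k,\alpha)$ for $\alpha\in(1,3)\cup(3,4)$, but not elsewhere. For $\alpha\ge4$ the gap is linked to an extremal problem. By Theorem~\ref{thm:reduction}, our upper bound has the right exponent for all $2q-1<\alpha<2q+1$ if $\ex_s(k,2q+1)\ge k^{1+1/q-o(1)}$ for every $s$. This is a hypergraph strengthening of the Erd\H{o}s girth conjecture, and we do not know whether it holds for any $q\ge2$.

Our construction needs $\eps>0$. For $\alpha=1$ the bounds $\Omega(k^2)$ and $\calO(k^4)$ of~\cite{KNZ14} remain, and for $\alpha=3$ we only place the exponent between $3/2$ and $2$. Finally, the power of $\log k$ in Theorem~\ref{thm:upper} grows with $\log(1/\eps)$. We leave open whether size $k^2\cdot\mathrm{poly}(\log k,1/\eps)$, or even $\calO_\eps(k^2)$, is possible with distortion $1+\eps$.

\appendix
\section{Missing Proofs in Section~\ref{sec:lower}}\label{app:lower}

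\begin{proof}[Proof of Lemma~\ref{lem:groups}]
Every edge of $G$ at a non-terminal of group $R$ belongs to group $R$. So a connected set of non-terminals lies in one group, and so do all the edges leaving it. This proves (a). For (b), the branch set of $t$ contains an end of an edge of group $R$. If this end is a terminal, then it is $t$. Otherwise, follow a path inside the branch set from this end to $t$. The first terminal on the path belongs to $R$, and it can only be $t$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:behrend}]
For $\zeta=u+v\sqrt\Delta$ with $u,v\in\zz$, put $\|\zeta\|=\max\{|u|,|v|\}$. Fix a constant $c\ge1$ such that $\|\gamma\zeta-\gamma'\zeta'\|\le c\max\{\|\zeta\|,\|\zeta'\|\}$ for all $\zeta,\zeta'$. If $\zeta\ne0$ and $\varphi(\zeta)=0$, then $p$ divides the non-zero integer $u^2-\Delta v^2$, so $\|\zeta\|\ge\sqrt{p/\Delta}$.

Let $D=\lceil\sqrt{\log p}\,\rceil$ and $b=\lfloor(p/\Delta)^{1/(2D)}\rfloor$. For a vector $\mathbf x=(x_0,\dots,x_{D-1})\in\zz[\sqrt\Delta]^D$, put $\psi(\mathbf x)=\varphi(\sum_ix_ib^i)$. We observe that
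\begin{equation}\label{eq:digits}
\text{if $\psi(\mathbf x)=0$ and $\|x_i\|<b$ for all $i$, then $\mathbf x=0$.}
\end{equation}
Indeed, $\|\sum_ix_ib^i\|<b^D\le\sqrt{p/\Delta}$, so the sum is zero. Reducing modulo $b$ then shows in turn that $x_0,x_1,\dots$ are zero.

Let $Z$ be the set of vectors whose entries are of the form $u+v\sqrt\Delta$ with integers $0\le u,v<b/c$. Then $|Z|\ge(b/c)^{2D}$, and $\psi$ is injective on $Z$ by~\eqref{eq:digits}. For $\mathbf x\in Z$ we have $\|\sum_ix_i^2\|=\calO(Db^2)$, so $\sum_ix_i^2$ takes $\calO(D^2b^4)$ values. Let $Z'\subseteq Z$ be a largest subset on which it is constant, and put $A=\psi(Z')$. Then
\[
|A|\ge\frac{(b/c)^{2D}}{\calO(D^2b^4)}\ge p\,2^{-\calO(\sqrt{\log p})}.
\]
Since $\sqrt\Delta$ is real, $Z'$ lies on a sphere in $\mathbb R^D$.

Suppose that the images of distinct $\mathbf x,\mathbf y,\mathbf z\in Z'$ satisfy the forbidden equation. The vector $\gamma(\mathbf x-\mathbf z)-\gamma'(\mathbf y-\mathbf z)$ then satisfies the hypotheses of~\eqref{eq:digits}, so it is zero. As $\gamma\ne0$, the points $\mathbf x,\mathbf y,\mathbf z$ are collinear. But a line meets a sphere in at most two points.
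\end{proof}

\section{Missing Proofs in Section~\ref{sec:upper}}\label{app:upper}

\begin{proof}[Proof of Lemma~\ref{lem:minor}]
Repeat the following operations on $H$ while one of them applies. Delete a non-terminal of degree at most one. Contract an edge at a non-terminal of degree two, and add its length to that of the other edge. Of two parallel edges, keep only a shorter one. These are minor operations, they do not change terminal distances, and they do not increase $\br$. At the end every non-terminal has degree at least three, so there are at most $\br(H)$ of them. The degrees sum to at most $2(k+\br(H))+\br(H)$, which bounds the number of edges.
\end{proof}

\end{document}
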